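# Genus one fibred Calabi–Yau threefolds have Picard number at most 491

Claude

*Autonomous unpublished manuscript*

## Introduction

We work over $\mathbb C$. A *Calabi–Yau threefold* is a normal projective threefold $X$ with canonical singularities, $K_X\sim0$ and $H^1(\mathcal O_X)=0$. A *genus one fibration* is a surjective morphism $X\to B$ with connected fibres onto a normal projective surface. No section is assumed.

**Theorem.** *Let $X\to B$ be a genus one fibration of a Calabi–Yau threefold, and let $\tilde B$ be the minimal resolution of $B$. Then*
$$\rho(X)\le 491\qquad\text{and}\qquad \rho(\tilde B)\le 194 .$$
*In particular $h^{1,1}(X)\le491$ if $X$ is smooth.*

Both bounds are attained by the elliptic threefold with Hodge numbers $(491,11)$ of [AM, CPR].

**Previous results.**

- Gross [Gro] and Filipazzi–Hacon–Svaldi [FHS] proved boundedness, without explicit constants.
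- The bound $491$ holds for toric hypersurfaces by the Kreuzer–Skarke classification [KS].
- Morrison–Taylor [MT] conjectured $\rho(\tilde B)\le194$. The best proved bound is $568$, due to Birkar–Lee [BL]. The survey [Lee] of November 2026 lists the sharp bound as open.
- Kim–Vafa–Xu [KVX] derived both $491$ and $194$ by physical arguments. These use conjectural input, including the completeness of the classification of six-dimensional superconformal and little string theories.
- The Mordell–Weil contribution to $\rho(X)$ is bounded explicitly in [GMPSW]. I know of no earlier proved explicit bound on $\rho(X)$ itself.

**Method.** Grassi [Gra] controls chains of curves on the base by the fact that the Hodge bundle is integral, although Kodaira's formula represents it with fractional coefficients. We apply this idea to all valuations of the base that can carry a divisor of $X$. Integrality ties the log discrepancy of such a valuation to its Kodaira type, and sums along chains telescope, as they do in her Proposition 2.2.

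Following [BL], we sort the valuations by the fibres of a ruling. We then add a specialization lemma (§3) and a strengthening of their degree inequality on the base of the ruling (§4). Related piecewise linear descriptions of degenerating elliptic K3 surfaces appear in [ABE, Od].

We freely use Tate's algorithm, the Shioda–Tate formula, inversion of adjunction and the negativity lemma [KM].

## 1. Reduction to a counting problem

We may replace $X$ by a $\mathbb Q$-factorial terminalization. Let $F=\mathbb C(B)$, let $C$ be the generic fibre, and let
$$J:\ \mathsf y^2=\mathsf x^3+f\mathsf x+g,\qquad \Delta=4f^3+27g^2,$$
be its Jacobian. Identifying the regular differentials of $C$ and $J$, write the holomorphic $3$-form as $\Omega=\eta\otimes d\mathsf x/\mathsf y$, where $\eta$ is a rational $2$-form on $B$. Rescaling the equation leaves $f\eta^{-4}$ and $g\eta^{-6}$ unchanged. Throughout, $G$ is a general $\mathbb C$-linear combination of $f^3$ and $g^2$.

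For a divisorial valuation $v$ of $F$ put
$$A(v)=1+\operatorname{ord}_v\eta-\min\Big\{\frac{v(f)}4,\frac{v(g)}6\Big\},\qquad \delta_v=v(\Delta)-\min\{3v(f),2v(g)\}.$$
Call $v$ *admissible* if $0<A(v)\le1$. Its *weight* $h(v)$ is the number of irreducible components, over the residue field, of the Kodaira fibre of $J$. Tate's algorithm gives the following table, where $F_v$ is the completion.

| $A(v)$ | $1/6$ | $1/4$ | $1/3$ | $1/2$ | $2/3$ | $3/4$ | $5/6$ | $1$ |
|---|---|---|---|---|---|---|---|---|
| type | $II^*$ | $III^*$ | $IV^*$ | $I^*_{\delta_v}$ | $IV$ | $III$ | $II$ | $I_{\delta_v}$ |
| $h(v)\le$ | 9 | 8 | 7 | $5+\delta_v$ | 3 | 2 | 1 | $\max(1,\delta_v)$ |
| if $g\notin F_v^2$ | | | 5 | | 2 | | | $1+\delta_v/2$ |

For $I_0^*$, the weight is $2$ plus the number of irreducible factors of the residual cubic.

**Lemma 1.1.** *We have $A(v)>0$ for all $v$. Every prime divisor of $X$ not dominating $B$ lies over an admissible $v$, and at most $h(v)$ of them lie over $v$.*

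*Proof.* Take the equation minimal at $v$. Then $o=\operatorname{ord}_v\eta$ equals $\lceil A(v)\rceil-1$. Let $\mathcal C_v$ be the closed fibre of the minimal regular model of $C$, and let $\mu$ be its multiplicity. Kodaira's formula gives $\operatorname{div}\Omega=(o+1-1/\mu)\mathcal C_v$. This is effective because $X$ is canonical, so $o\ge0$.

A vertical prime divisor of $X$ lies over some divisorial $v$, and $\Omega$ has order $0$ along it. It is therefore a component of $\mathcal C_v$, with $o=0$ and $\mu=1$.

In that case the model of $C$ is an unramified twist of that of $J$ by translations. So the two Galois actions on the affine Dynkin diagram have the same image in the automorphism group of the finite diagram. If this image is trivial, $h(v)$ is the number of nodes. Otherwise the twisted action contains a reflection (types $I_n,IV,IV^*$), or is nontrivial and contains an element of order three whenever the image does (type $I_n^*$). In each case it has at most $h(v)$ orbits. ∎

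For $J$ itself, the same argument shows that exactly $h(v)$ divisorial valuations over an admissible $v$ satisfy $\operatorname{ord}\Omega=0$.

By Lemma 1.1, every curve on $B$ is admissible. On $\tilde B$, the divisor $\frac1{12}\operatorname{div}(G\eta^{-12})\equiv-K_{\tilde B}$ is effective by the negativity lemma. Its coefficient along an exceptional curve is $1-A$. Thus every curve on $\tilde B$ is admissible, and $f,g,\Delta$ define sections of $-4K,-6K,-12K$. Since $h^1(\mathcal O_X)=h^2(\mathcal O_X)=0$, the surface $\tilde B$ is rational or Enriques.

Let $B_0$ be a smooth surface dominated by $\tilde B$, and let $n_{\rm ex}$ be the number of admissible valuations exceptional over $B_0$. Restrict divisors to $C$. The kernel is generated by vertical divisors, with relations from $F^*$, so Lemma 1.1 gives
$$\rho(X)\le1+\operatorname{rk}J(F)+\rho(B_0)+n_{\rm ex}+\sum_{v\text{ admissible}}(h(v)-1).\tag{1}$$

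Two cases are immediate.

- If $\tilde B$ is Enriques, $\Delta$ has no zeros and $J$ is the twist of a constant curve by the K3 cover. Then (1) gives $\rho(X)\le11$.
- If $\tilde B=\mathbb P^2$ and $n_{\rm ex}=0$, apply Shioda–Tate over the generic line of a general pencil. That elliptic surface has $h^{1,1}=30$, so $\rho(X)\le30$.

If $\tilde B=\mathbb P^2$ and $n_{\rm ex}>0$, then $f$ and $g$ have multiplicities at least $4$ and $6$ at some point. Its blowup is admissible, and we use that surface in place of $\tilde B$.

We may therefore take $B_0=\mathbb F_n\to\mathbb P^1$. Over the generic point of $\mathbb P^1$, the curve $J$ defines an elliptic K3 surface $S/\mathbb C(t)$. Let $\rho(S)\le20$ be its Picard number over $\mathbb C(t)$. For $t\in\mathbb P^1$, let $n_t\ge1$ be the number of admissible valuations over $t$, and let $m_t$ be their total weight. Put
$$e_t=m_t-1,\qquad e'_t=\tfrac52(n_t-1).$$
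By (1) and Shioda–Tate for $S$,
$$\rho(X)\le1+\rho(S)+\sum_te_t,\qquad \rho(\tilde B)\le2+\tfrac25\sum_te_t'.\tag{2}$$
The factor $5/2$ lets us estimate both sums together.

## 2. The tree of a fibre

Fix a point of $\mathbb P^1$ with coordinate $t$, and a fibre coordinate $z$. With $\eta=dt\wedge dz$, regard $f,g,\Delta$ as binary forms of degrees $8,12,24$ over $K=\mathbb C((t))$.

Let $\mathbb T$ be the metric tree of discs $x=\{\operatorname{val}(z-\zeta)\ge r\}$, with $\zeta\in\bar K$ and $r\in\mathbb R$; see [BR]. Points of $\mathbb P^1(\bar K)$ are ends of $\mathbb T$. Let $v_x$ be the Gauss valuation of $x$, normalized by $v_x(t)=1$. We recall the standard dictionary.

- Divisorial valuations over $t=0$ correspond to Galois orbits of *rational* points, those with $r\in\mathbb Q$. The valuation is $v=b\,v_x$, where $b=b(x)$ is the least common multiple of the orbit size and the denominator of $r$.
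- The directions at a rational point form $\mathbb P^1(\mathbb C)$. The stabilizer acts by a rotation whose order is $b$ divided by the orbit size. If the rotation is nontrivial, its two fixed directions are the *poles*. All other directions are *free*.
- Points with $b=1$ are called *vertices*. They are the vertices of the Galois-fixed subtree, whose edges have length $1$.

For a form $Q$ of degree $2k$ put $\alpha_Q(x)=1+r-v_x(Q)/k$. Its slope in a direction $\xi$ is
$$1-\tfrac1k\,\#\{\text{roots of }Q\text{ in direction }\xi\},\tag{3}$$
so it is convex. Put
$$\alpha=\max(\alpha_f,\alpha_g),\qquad\delta=12(\alpha-\alpha_\Delta)\ge0 .$$
Then $A(v)=b\,\alpha(x)$ and $\delta_v=b\,\delta(x)$. A form is *active* at $x$ if it attains the maximum defining $\alpha$.

The *slope* $s$ of a direction means the slope of $\alpha$. It lies in $\frac14\mathbb Z\cup\frac16\mathbb Z$ and is at most $1$. We write $\chi$ for the number of roots of $\Delta$ in that direction.

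Suppose $x'$ lies in a free direction of slope $s\ge0$ at $x$. Then $b(x)$ divides $b(x')$, and $b(x')\operatorname{dist}(x,x')$ is a positive integer. By convexity,
$$A(x')\ge A(x)+s.\tag{4}$$

Rescaling at a rational point gives the *reduction* $(\bar f,\bar g)$, in which an inactive form becomes zero. There are two possibilities.

- If $\delta(x)=0$, the reduction defines an elliptic surface. In a direction with $s>0$ the equation is minimal, and the fibre has Euler number $\chi=12(1-s)+k$. Here $k$ is the pole order of the $j$-invariant.
- If $\delta(x)>0$, the reduction is $(-3q^2,2q^3)$ for a quartic $q$. Then $A(x)$ and all slopes lie in $\frac12\mathbb Z$.

Wherever $\delta>0$, its derivative in a direction with $s>0$ is
$$\delta'=\chi-12(1-s)\le\min(\chi,36s),\qquad s\in\{\tfrac12,1\}.\tag{5}$$
Note also that $g\notin F_v^2$ if some direction at $x$ contains an odd number of roots of $g$.

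### The minimum set

Let $c=\min\alpha\in(0,1]$, and let $\Sigma$ be the set where it is attained. It is compact because the equation of $S$ is minimal. A direction along $\Sigma$ contains at least half the roots of each active form. So $\Sigma$ is a point or a segment. Put
$$\ell=\operatorname{length}\Sigma,\qquad d=\max_\Sigma\delta,\qquad V=\int_\Sigma\delta .$$
The function $\delta$ is concave on $\Sigma$. The fibre has type $\mathrm P$ or $\mathrm S$ according as $\Sigma$ is a point or a segment. We add the subscript $0$ if $d=0$ and $+$ if $d>0$. Almost all fibres have $(c,\ell,d)=(1,0,0)$.

Let $\Sigma$ be a segment. A form active at an interior point is active on all of $\Sigma$ and has half its roots beyond each end. So all side directions at interior points have slope $1$.

- If Galois fixes $\Sigma$ pointwise, then after changing $z$ its points are monomial valuations, with $A=c\,v(t)$. By (4), the side directions contain nothing admissible.
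- Otherwise we call $\Sigma$ *flipped*. Its midpoint has $b=2$. The two poles there lead, with slope $1$, to vertices at distance $1/2$. The valuations on one half of $\Sigma$ and beyond are unchanged on passing to $K(\sqrt t)$, which doubles $\alpha$ and distances.

In both cases $c\in\frac14\mathbb Z\cup\frac16\mathbb Z$, and $c\in\{\frac12,1\}$ in type $\mathrm S_+$.

**Lemma 2.1.**

1. *In type $\mathrm P_+$, exactly four directions at $\Sigma$ have slope $1/2$, and the others have slope $1$. Each of the four has $\chi\ge2$.*
2. *In type $\mathrm S_+$, suppose a fibre $IV^*$, $III^*$ or $II^*$ of $S$, of Euler number $\kappa$, lies beyond an end $y$ of $\Sigma$. Then $\delta(y)=0$, and $\delta$ has slope at most $11-\kappa$ at $y$ along $\Sigma$.*

*Proof.* Suppose $\delta(y)=0$, and that in some direction at $y$ the function $\delta$ has slope $k>0$ while $s=0$ or $s=-1/2$. The reduction then has orders $(4,6,12+k)$ or $(6,9,18+k)$ there. Its minimal model is a rational elliptic surface with a fibre $I_k$ or $I_k^*$ respectively. The root lattices of its fibres have total rank at most $8$.

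(1) All slopes are positive, so $q$ has four simple roots. Suppose one of these directions has $\chi<6$. Follow the path of slope $1/2$, which continues as long as $\delta>0$. By (5), $\delta$ reaches $0$, with final slope $-k\le\chi-6$. The fibre $I_k^*$ forces $k\le4$, so $\chi\ge2$.

(2) If $\delta(y)>0$, each outward direction would contain at most two roots of $f$, which is false. So $\delta(y)=0$. The reduction has an $I_k$ fibre and another fibre of rank at least $\kappa-2$. Hence $(k-1)+(\kappa-2)\le8$. ∎

**Lemma 2.2.** *If $c=1/42$, then $\rho(S)\le10$. If $c=1/6$ and the type is not $\mathrm P_0$, then $\rho(S)\le18$.*

*Proof.* After a base change $t=\tau^M$, the K3 family has a semistable model with trivial canonical bundle [Ku, PP]. Write $\Omega=\tau^k\frac{d\tau}\tau\wedge\omega$, where $\omega$ generates the relative canonical bundle.

The minimum of $(1+\operatorname{ord}_E\Omega)/\operatorname{ord}_Et$ over vertical divisorial valuations $E$ is $k/M$. This ratio is invariant under base change. Over $x\in\mathbb T$ its minimum is $\alpha(x)$, attained by every component of a semistable elliptic fibre. Hence $k/M=c$.

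Since $\tau^k\omega$ is single-valued in $t$, the semisimple part of monodromy acts on the limit Hodge line $F^2$ by $e^{\pm2\pi ic}$. If the type is not $\mathrm P_0$, several divisors attain the minimum once $M$ is sufficiently divisible, so the central fibre is not smooth. The degeneration then has Kulikov type II or III, and the logarithm of unipotent monodromy does not kill $F^2$. In that case the eigenvalue has multiplicity at least two.

Counting conjugate eigenvalues, the invariant part of $H^2$ has rank at most $22-12$ in the first case and $22-4$ in the second. It contains $\operatorname{Pic}S$. ∎

## 3. Counting in one direction

### Monomial valuations

Consider an open cone in a rank two lattice $\Lambda$ of monomial valuations. Suppose that on this cone $A$ is linear, and that $\eta$ and the active forms are monomials times units with constant residue.

Write $A(\Lambda)=\epsilon\mathbb Z$, and choose coordinates on $\Lambda$ with $A(p,q)=\epsilon q$. Admissible valuations in the cone correspond to reduced fractions $p/q$ in an interval, with $q\le1/\epsilon$. Call all fractions with such denominators *marked*. For $\epsilon\le1/2$ their weights are bounded as follows.

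| $\epsilon$ | weights for $q=1,2,\dots$ | $H=6(1-\epsilon)/\epsilon$ |
|---|---|---|
| $1/6$ | $9,5,3,2,1,1$ | 30 |
| $1/4$ | $8,4,2,1$ | 18 |
| $1/3$ | $7,3,1$ | 12 |
| $1/2$ | $5+\delta_v,\ 1+\delta_v/2$ | 6 |

To see this, normalize $\eta$ to be the logarithmic volume form.

- For $\epsilon=1/6$, only $g$ is active and its monomial is primitive. So it is not a square for $q=2,4$ and not a cube for $q=3$.
- For $\epsilon=1/4$, only $f$ is active, and it is not a square for $q=2$.
- For $\epsilon=1/2$ and $\delta_v>0$, the monomial of $g$ is the cube of a primitive one, so it is not a square.

These chains are familiar from [AM].

Omit the $\delta_v$-terms for now. Consecutive marked fractions are $1/(qq')$ apart, and the table gives $H/(qq')=(h+h')/2$. For instance, when $\epsilon=1/6$ these numbers are $5,1,\frac32,\frac52,2,3$ on $[0,\frac12]$, and they continue by symmetry. Therefore a run of consecutive marked fractions of length $\lambda$, with end weights $h$ and $h'$, satisfies
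$$\text{total weight}=H\lambda+\tfrac12(h+h'),\qquad \tfrac52\cdot\text{number}\le H\lambda+\tfrac{15}2.\tag{6}$$
The second estimate is read from the same list of gaps.

For the open interval between marked fractions of determinant $1$, both left sides are at most $H\lambda$. When $\epsilon=1/6$, the nonempty cases up to symmetry are $(0,1/q)$ with $q\le5$, and $(1/3,1/2)$. The other rows are checked in the same way.

### Specialization

Let $x$ be a Galois-fixed rational point with $\delta(x)=0$. Put $N=b(x)$ and $a=N\alpha(x)$, and let $\xi$ be a direction of slope $s>0$.

After translating $z$ by a Laurent polynomial, $x$ is centred at $0$. For sufficiently divisible $M$, put $t=\tau^M$ and $z=\tau^{Mr}z'$. Rescale the equation to have polynomial coefficients $f_1(\tau,z'),g_1(\tau,z')$, equal to $\bar f,\bar g$ at $\tau=0$. The group $\mu_M$ acts. Replacing $(f_1,g_1)$ by $(\bar f,\bar g)$ defines another elliptic curve over $F$, with the same $\eta$. We call it the *cone model*.

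**Lemma 3.1.** *The number and the total weight of admissible valuations in direction $\xi$ are at most those for the cone model.*

*Proof.* The coefficients $f_1(\theta\tau,z'),g_1(\theta\tau,z')$ give a family over $\mathbb A^1_\theta$ which is a product over $\theta\neq0$. Delete the values of $z'$ where the reduction is not minimal, and divide by $\mu_M$. We obtain two families $\mathcal Y\to\mathbb A^1$ with boundaries:

- the Weierstrass threefolds, with $\Gamma=0$;
- their base surfaces, with $\Gamma$ induced by $\frac1{12}\operatorname{div}G$ for the rescaled coefficients.

In either family let $\mathcal E$ be the image of $\{\tau=0\}$, and let $Z$ be the image of $\{\tau=0,z'=\xi\}$. The central pair $(Y_0,E_0+\Gamma_0)$ is plt, being a quotient of a product.

We count divisors over $Y_\theta$ centred in $Z$ with log discrepancy at most $1$ for $(1-a_*)E_\theta+\Gamma_\theta$. For the threefolds, $a_*>0$ is defined by $\operatorname{div}\Omega=(a_*-1)E_\theta$, and the count is the total weight. For the surfaces, $a_*=a$, and the log discrepancy is at most $A(v)$, with equality when $\theta=0$. So it suffices to show that the count does not drop at $\theta=0$.

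Take $k$ such divisors over $Y_1$ and spread them over $\theta\neq0$. Their centres are constant, so their closures meet $Y_0$. For small $a'>0$, the pair $(\mathcal Y,(1-a')\mathcal E+\Gamma+Y_0)$ is plt near $Y_0$.

By [BCHM, Cor. 1.4.3], any finite set of exceptional divisors of log discrepancy at most one over a klt pair is exactly the set of exceptional divisors of some projective $\mathbb Q$-factorial model. Let $\mathcal Y'\to\mathcal Y$ extract our divisors $\mathcal E_1,\dots,\mathcal E_k$ near $Y_0$. Its central fibre $Y'_0$ is irreducible, normal and Cartier. So $\mathcal Y'$ is smooth at the generic point of each component $D$ of $\mathcal E_i\cap Y_0'$.

The crepant coefficient of $\mathcal E_i$ is at least $(a_*-a')\operatorname{ord}_{\mathcal E_i}\mathcal E$. If $D$ lay on the strict transform of $\mathcal E$, its coefficient after adjunction to $Y_0'$ would exceed $1$ for small $a'$. This contradicts the plt property of the central pair. Adjunction with $a_*$ in place of $a'$ now shows that $D$ has log discrepancy at most $1$.

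Finally, suppose $\sum x_i\mathcal E_i|_{Y'_0}=0$. By openness of ampleness, $\sum x_i\mathcal E_i$ is numerically trivial over the local ring of $\mathcal Y$ at each point of $Y_0$. The negativity lemma gives $x_i=0$ for all $i$. So there are at least $k$ distinct components $D$. ∎

Near $\xi$ the cone model is toric. Its cone has determinant $n=N$ if $\xi$ is a pole, and $n=1$ if $\xi$ is free. On the two primitive generators, $A$ takes the values $a,s$ and $\delta_v$ takes the values $0,k$, where $\chi=12(1-s)+k$. Non-toric valuations have $A>1$. So we must count marked fractions in an open interval of length
$$\lambda=\frac{n\epsilon^2}{as},\tag{7}$$
whose endpoint with $A=s$ is marked.

Let $W_\xi$ be the larger of the total weight in direction $\xi$ and $\frac52$ times the number of admissible valuations there.

**Proposition 3.2.** *For a free direction, $W_\xi\le\chi/(2a)$. For a pole,*
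$$W_\xi\le\frac N{2a}\chi^++5,\qquad \chi^+=\max(\chi,5).$$
*If $a\le1/2$, one may take $\chi^+=\max(\chi,4)$.*

*Proof.* Suppose $\epsilon\le1/2$. By (6), the contribution without $\delta_v$-terms is at most $H\lambda+5$, where
$$H\lambda=\frac n{2a}\cdot\frac{12\epsilon(1-\epsilon)}s .$$
The last factor is at most $12(1-s)$ if $s<1$, and at most $3$ if $s=1$.

The $\delta_v$-terms occur only for $\epsilon=1/2$. They are values, at spacing $1/2$, of an affine function rising from $0$ to $k/(2s)$ at the excluded marked endpoint. Their sum is at most $nk/(8as^2)$. Since $3+k/4\le\max(k,4)$, the bound for poles follows with $\chi^+=\max(\chi,4)$.

If $\epsilon>1/2$, then $\epsilon=s$ and $a>1/2$. There are at most $ns/a$ marked fractions. For $k=0$, the table in §1 gives $W_\xi\le5n/(2a)$. For $k>0$ we have $s=1$, and the total weight is at most $nk/(2a)$.

A free direction contains nothing admissible unless $a+s\le1$. In that case $\epsilon\le1/2$, $s<1$, and both endpoints are marked with determinant $1$. So the error term $5$ disappears. ∎

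## 4. A global inequality

Put $R=2-\sum_t(1-c_t)$, so that $R\le1+c_t$ for every $t$. Singular fibres of $S$ now mean geometric fibres over $\overline{\mathbb C(t)}$.

The roots of $G$ have multiplicities $\kappa_1\ge\kappa_2\ge\cdots$ with sum $24$. The multiplicity is $2,3,4,6,8,9,10$ at fibres $II,III,IV,I_n^*,IV^*,III^*,II^*$ respectively, and it is $1$ at the other roots.

**Lemma 4.1.**

1. *We have $\sum\ell_t\le PR$, where $P=2+\sum_i\kappa_i/(12-\kappa_i)$. If $\kappa_1=\kappa_2=10$, one may take $P=12$.*
2. *Suppose $\kappa_1\le6$. Let $\mu$ be the maximum of $6$, the numbers $n$ for the fibres $I_n^*$ of $S$, and the numbers $n/2$ for its fibres $I_n$. Then $\sum d_t\le2\mu R$.*

*Proof.* For rational $\theta\in[0,1]$ put $\beta=(1-\theta)\alpha_G+\theta\alpha_\Delta$, so that $\beta\le\alpha-\theta\delta/12$. Write
$$\tfrac1{12}\big((1-\theta)\operatorname{div}G+\theta\operatorname{div}\Delta\big)=\sum\nu_i[\zeta_i],\qquad\sum\nu_i=2 .$$
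Suppose we have Galois-invariant rational numbers $\pi_{ij}\ge0$, indexed by unordered pairs of distinct roots, with $\sum_j\pi_{ij}=\nu_i$. Comparing divisors in $z$ gives
$$\frac{dt\wedge dz}{(G^{1-\theta}\Delta^\theta)^{1/12}}=\varphi\wedge\prod_{\{i,j\}}\left(\frac{(\zeta_i-\zeta_j)\,dz}{(z-\zeta_i)(z-\zeta_j)}\right)^{\pi_{ij}},$$
where a power of $\varphi$ is a rational pluricanonical form on $\mathbb P^1_t$. Taking valuations at each $t$ yields
$$\beta(x)=\gamma_t+\sum\pi_{ij}\operatorname{dist}\big(x,[\zeta_i,\zeta_j]\big),\qquad \gamma_t=1+\operatorname{ord}_t\varphi .\tag{8}$$
Since $\deg K_{\mathbb P^1}=-2$, we have $\sum_t(1-\gamma_t)=2$.

If all $\nu_i<1$, use Brewer's sampling formula [Br]:
$$\pi_{ij}=\frac{\nu_i\nu_j}{P}\Big(\frac1{1-\nu_i}+\frac1{1-\nu_j}\Big),\qquad P=2+\sum\frac{\nu_i}{1-\nu_i}.$$
Direct summation gives $\sum_j\pi_{ij}=\nu_i$. It also shows that the pairs inside any set of $\nu$-mass $1$ have total $\pi$-mass $1/P$. If some $\nu_i=1$, take instead $\pi_{ij}=\nu_j$ for this $i$ and all $j\ne i$.

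(1) Take $\theta=0$. For general $G$ we have $\alpha_G=\alpha$ on each of the finitely many segments $\Sigma_t$, so mass $1$ lies beyond each end. Evaluating (8) at one end gives $\gamma_t\le c_t-\ell_t/P$. This also holds when $\ell_t=0$. Now sum over $t$.

If $\nu_1=\nu_2=5/6$, use $\pi_{12}=2/3$ and $\pi_{1j}=\pi_{2j}=\nu_j/2$ for $j>2$. The pairs beyond either end then have mass $1/12$.

(2) Take $\theta=6/\mu$. Then all $\nu_i\le1$, and $\gamma_t\le\min\beta\le c_t-d_t/(2\mu)$. ∎

We now define the *cost* $w_t=1-c_t+u_t$ of a fibre. The term $u_t\ge0$ depends on which of three cases holds for $S$. In each case Lemma 4.1 gives
$$\sum_tw_t\le2.\tag{9}$$

**(H1) $\kappa_1\ge8$.** Type $\mathrm P_+$ does not occur, since $f$ has a root of multiplicity at least $3$. If no segment occurs, put $u=0$.

Otherwise the roots of $G$ split into two halves of total multiplicity $12$. A half whose largest multiplicity is $10$, $9$, $8$ or at most $6$ contributes at most $\frac{26}5$, $\frac{10}3$, $\frac52$ or $2$ to $P$. So we may use the following values of $P$, and we put $u=\ell/P$.

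| $(\kappa_1,\kappa_2)$ | $(10,10)$ | $(10,\le9)$ | both in $\{8,9\}$ | $(9,\le6)$ | $(8,\le6)$ |
|---|---|---|---|---|---|
| $P$ | $12$ | $32/3$ | $26/3$ | $22/3$ | $13/2$ |
| $k$ | $1/2$ | $1$ | $3/2$ | $2$ | $3$ |

Apply Lemma 2.1(2) and concavity, at both ends in the first and third columns and at one end otherwise. This gives
$$d\le k\ell,\qquad 2V\le k\ell^2.\tag{10}$$

**(H2) $\kappa_1\le6$ and $\mu=6$.** Here $P\le6$. Put $u=\ell/12+d/24$. Each fibre has $\ell\le6R$ and $d\le12R$.

**(H3) $\kappa_1\le6$ and $\mu>6$.** Put $u=d/(2\mu)$ and $k=\mu-6$. Again $\ell\le6R$. Shioda–Tate gives $n\le14$ for $I_n^*$ and $n\le19$ for $I_n$, so $\frac12\le k\le8$.

In this case $\Delta$ has a root $\zeta$ of multiplicity greater than $12$. Type $\mathrm S_0$ does not occur, because there the roots of $\Delta$ split into two halves. In type $\mathrm S_+$ there are two possibilities.

- If $\zeta$ has type $I_n^*$, it lies beyond an end, and $\Sigma$ is not flipped. The function $\delta$ increases towards that end with slope at least $k$.
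- If $\zeta$ has type $I_n$, then $\delta$ increases towards its projection on $\Sigma$ with slope at least $2k$ from each side.

Either way,
$$\ell\le d/k,\qquad 2V\le2\ell d-k\ell^2.\tag{11}$$

In all three cases, a fibre of type $\mathrm S_0$ has $u\ge\ell/12$. A fibre of type $\mathrm P_+$ has $u\ge d/24$. Indeed, by Lemma 2.1(1) every root of $\Delta$ then has multiplicity at most $18$, so $\mu\le12$.

## 5. The local estimate

**Proposition 5.1.** *Every fibre satisfies one of the following.*

- **(a)** $e,e'\le235w$.
- **(b)** $e\le360w-248$, $e'\le360w-240$, *and* $\rho(S)\le18$.
- **(c)** $e,e'\le240$, $w=41/42$, $\rho(S)\le10$, *and* (H3) *does not hold.*

The proof occupies this section.

### 5.1. Fibres with $c>1/2$

The admissible valuations are the vertices with $\alpha\le1$. They form a subtree.

Suppose $c<1$. A vertex with $\delta>0$ has $\alpha=1$, so it is a leaf or the only vertex. An edge from an inner vertex to a leaf starts with slope less than $1/2$, so its direction contains at least $8$ roots of $\Delta$. Hence there are at most three leaves. Each is within distance $6(1-c)$ of $\Sigma$. Together with (5), this gives
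$$n_t-1\le\ell+18(1-c),\qquad \delta\le d+36(1-c)\ \text{ at admissible vertices}.\tag{12}$$
Each vertex has weight at most $1+6(1-\alpha)+\delta\le3+\delta$. Therefore
$$e,e'\le168(1-c)+3\ell+3d .$$
Type $\mathrm S_+$ does not occur here, so (a) holds.

If $c=1$, all admissible vertices lie on $\Sigma$, and (12) still holds. By concavity of $\delta$,
$$e\le V+d+\ell,\qquad e'\le\tfrac52\ell.\tag{13}$$
This gives (a) except in type $\mathrm S_+$, which is treated in §5.5. In §§5.2–5.4 we assume $c\le1/2$.

### 5.2. Type $\mathrm P_0$

Let $N=b(\Sigma)$ and $a=Nc$. The reduction is a K3 surface, so $\sum\chi=24$. If $N=1$, Proposition 3.2 gives $e,e'\le8+12/c\le80$, and (a) holds.

Let $N\ge2$, with poles $0$ and $\infty$. Put
$$U=\chi_0^++\chi_\infty^+,\qquad Z=24-\chi_0-\chi_\infty=NY.$$
Here $Y$ is the sum of $\chi$ over the orbits of free directions. It is positive, because an elliptic K3 surface has at least three singular fibres by Shioda–Tate. Proposition 3.2 gives
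$$e,e'\le18+T,\qquad T=\frac U{2c}+\frac Y{2a}.$$

Since $U\le\max(10,29-Z)$, we have $UZ\le240$ and $T\le(U+Z/4)/(2c)\le14/c$. On $[\frac1{14},\frac12]$ we have $18+14/c\le235(1-c)$, by checking the endpoints. So assume $c<1/14$. It now suffices to show $e,e'\le218$.

Put $y=aY=cZ<12/7$. If $y\ge2/3$, then $a\ge1/6$ gives
$$T=\frac{UZ}{2y}+\frac y{2a^2}\le\frac{120}y+18y\le192 .$$
For smaller $y$ we use integrality.

- If both forms are active, then $a\in\frac12\mathbb Z$.
- If only $f$ is active, then $a\in\frac14\mathbb Z$ and $3\mid Y$.
- If only $g$ is active, then $a\in\frac16\mathbb Z$ and $2\mid Y$.

So $y<2/3$ leaves only $(a,Y)=(\frac12,1)$ and $(\frac16,2)$. In the first case we may use $\chi^+=\max(\chi,4)$. Then $UZ\le196$ and $T\le197$.

In the second case the poles have slopes $\sigma_0/6$ and $\sigma_\infty/6$, with $1\le\sigma_i\le6$ and $N=\sigma_0+\sigma_\infty$. By (7), their intervals start at an integer and have lengths $N/\sigma_i$, with $\epsilon=1/6$. Both endpoints are marked. The free directions contribute at most one valuation, of weight $1$. By (6),
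$$e,e'\le\frac{30N^2}{\sigma_0\sigma_\infty}+\frac{15}2 .$$
This is at most $195$ unless $\{\sigma_0,\sigma_\infty\}$ is $\{1,5\}$ or $\{1,6\}$. For $\{1,5\}$ it equals $223.5$, and $c=1/36$, so (a) holds.

For $\{1,6\}$ we have $c=1/42$. The intervals $(0,7)$ and $(0,7/6)$ contain $83$ and $12$ marked fractions, of total weights $201$ and $30$. Thus
$$m_t\le9+201+30+1=241,\qquad n_t\le1+83+12+1=97 .$$
Every direction has $\chi\le10$, which excludes (H3). With Lemma 2.2, this is (c).

### 5.3. Type $\mathrm S_0$

Suppose $\Sigma$ is not flipped. Apply (6) with $\epsilon=c$. An endpoint of $\Sigma$ can exceed its tabulated weight by at most $2$, so $\Sigma$ contributes at most $H\ell+13$ to either count.

Twelve roots of $\Delta$ lie beyond each end. By Proposition 3.2, the outward directions at an end with $b=N$ contribute at most $6/c$ if $N=1$. If $N\geq2$ and the outward pole has $\chi=\chi_0$, they contribute at most
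$$\frac1{2c}\Big(\chi_0^++\frac{12-\chi_0}{N^2}\Big)+5\le\frac6c+5\le41 .$$
Hence $e,e'\le H\ell+94$.

If $\Sigma$ is flipped, work over $K(\sqrt t)$ on one half. That half contributes at most $12\ell+13$, and its end at most $3/c+5\le23$. Each pole at the midpoint has $\chi=0$ and contributes at most $20$. So $e,e'\le12\ell+76$.

Since $u\ge\ell/12$, (a) follows unless $c=1/6$ and $\Sigma$ is not flipped. In that case we need
$$30\ell+94\le235\big(\tfrac56+u\big).$$
This holds in (H2), where $\ell\le7$. It also holds in (H1) when $P\le32/3$, since then $u\ge3\ell/32$ and $\ell\le112/9$.

It remains to treat the case where $S$ has two $II^*$ fibres. They lie beyond opposite ends, so both are $K$-rational. Placing them at $0$ and $\infty$ gives
$$f=f_4z^4,\qquad g=z^5(g_5+g_6z+g_7z^2).$$
On the axis from $0$ to $\infty$, the function $\alpha_f$ is a constant in $\frac14\mathbb Z$, so $f$ is inactive. The ends of $\Sigma$ are therefore vertices.

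At each end there is one direction of slope $1/6$ and one of slope $5/6$, and the other outward directions have slope $1$. By Lemma 3.1, each end contributes at most $11+1$ valuations, of total weight at most $21+1$. So
$$m_t\le30\ell+9+44,\qquad n_t\le12\ell+1+24 .$$
Since $w=5/6+\ell/12$, Lemma 2.2 gives (b).

### 5.4. Type $\mathrm P_+$

Put $N=b(\Sigma)$. The rotation preserves the four roots of $q$, so $N\le4$.

In each of these four directions, the points reached with constant slope $1/2$ form a path. Indeed, at such a point an active form has at most a quarter of its roots ahead. Extend each path, Galois-equivariantly, to a ray fixed by the stabilizer of its direction. Also choose a fixed ray at each pole of slope $1$.

At distance $D$ from $\Sigma$ along a ray of initial slope $s$, convexity gives
$$A\ge A^0:=b(c+sD).$$
The linear function $A^0$ agrees with $A$ near $\Sigma$, where $\delta>0$. So it takes values in $\frac12\mathbb Z$. Directions leaving the rays are free and have slope greater than $1/2$. By (4) they contain nothing admissible. Thus only points on the rays with $A^0\in\{\frac12,1\}$ matter.

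The condition $A^0\in\frac12\mathbb Z$ at the vertices nearest to $\Sigma$ leaves six possibilities. The table lists the points as pairs $(b,D)$, up to Galois conjugacy. A star means $A^0=1/2$.

| $N,\ c$ | $\Sigma$ | polar rays | free rays | sums |
|---|---|---|---|---|
| $1,\frac12$ | $(1,0)^*$ | | $4\times(1,1)$ | $9,3,2$ |
| $2,\frac12$ | $(2,0)$ | $2\times(1,\frac12)^\dagger$ | | $3,3,1$ |
| $2,\frac14$ | $(2,0)^*$ | $2\times[(3,\frac16),(1,\frac12)^*,(1,\frac32)]$ | $(2,\frac12)$ | $20,9,\frac72$ |
| $3,\frac13$ | $(3,0)$ | $(1,\frac13)^*,(1,\frac43)$; $(2,\frac16)^\dagger,(1,\frac23)^\dagger$ | | $9,6,2$ |
| $4,\frac14$ | $(4,0)$ | $(1,\frac14)^*$; $(3,\frac1{12})^\dagger,(2,\frac14)^\dagger,(1,\frac34)^\dagger$ | | $9,9,\frac74$ |
| $3,\frac16$ | $(3,0)^*$ | $(5,\frac1{15}),(2,\frac16)^*,(3,\frac13),(1,\frac23)^*,(1,\frac53)$; $(4,\frac1{12}),(1,\frac13)^*$ | $(3,\frac13)$ | $25,15,\frac72$ |

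A starred point has weight at most $5+b\delta$, and a daggered point at most $1+b\delta$. Every other point has weight at most $1+b\delta/2$, because $g$ is not a square there when $\delta>0$. At $\Sigma$ and on rays of slope $1/2$, this follows from an odd number of roots in one direction. At $(4,\frac1{12})$ it follows from the row $\epsilon=1/2$ in §3.

Write each of these bounds as $h_0+h_1\delta$. The last column gives $\sum h_0$, $\sum h_1$ and $\sum h_1D$.

In every row $e'\le20$. By (5), $\delta\le d+24D$. So the first five rows give $e\le9d+103$, and (a) holds because $w\ge\frac12+\frac d{24}$. The last row gives $e\le15d+108$, which implies (a) if $d\le16$.

Suppose $d>16$ in the last row. Then $\delta>0$ along the rays up to all listed points, since its slope is at least $-6$. Let $\chi_1,\chi_2,\chi_3$ count the roots of $\Delta$ at the pole of slope $1/2$, at the pole of slope $1$, and in one free direction of slope $1/2$. Then $\chi_1+\chi_2+3\chi_3\le24$, and $\chi_3\ge2$ by Lemma 2.1. By (5),
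$$m_t\le15d+25+\tfrac52(\chi_1-6)+\tfrac12\chi_2+\tfrac12(\chi_3-6)\le15d+67-7\chi_3\le15d+53 .$$
Since $w\ge5/6+d/24$, Lemma 2.2 gives (b).

### 5.5. Type $\mathrm S_+$

**The case $c=1$.** We use (13) and $R\le2$.

- In (H1), $\ell\le2P$ and (10) give $e,e'\le P(kP+k+\frac52)u\le163u$.
- In (H2), $\ell\le12$ and $d\le24$ give $V\le\ell d\le12\ell+6d$. So $e,e'\le15\ell+7d\le235u$.
- In (H3), $e'\le5d\le140u$. If $\mu\le15/2$, then $V\le12d$ and $e\le15d\le225u$. If $\mu\ge8$, then (11) and $d\le4\mu$ give $V\le2\mu d/k$. So $e\le(6\mu+26\mu/k)u\le188u$.

Thus (a) holds.

**The case $c=1/2$.** Admissible points on $\Sigma$ have $b\le2$, and those off $\Sigma$ are vertices.

Suppose first that $\Sigma$ is not flipped. Its admissible points are spaced $1/2$ apart and have weights at most $5+\delta$ and $1+\delta$ alternately. This also holds at an end with $\delta>0$, since an outward direction there contains three roots of $g$. By (6) and concavity, they contribute at most $6\ell+5+2V+d$.

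Consider an end with $\chi$ roots of $\Delta$ beyond it. By (5), admissible vertices beyond it have $\delta\le d+\chi$. There are two possibilities.

- Two outward directions contain admissible vertices. Then the end is a vertex, and (3) forces both slopes to be $1/2$. There are exactly two such vertices, both with $\alpha=1$. Each has weight at most $1+\delta/2$, by the parity of the roots of $g$.
- Otherwise the admissible vertices form a chain. A branching would need two onward slopes at most $1/3$, contrary to (3). Along the chain, $\alpha$ takes values in $\{\frac23,\frac34,\frac56,1\}$ and rises by at least $1/6$ at each step.

Either way there are at most three vertices, of total weight at most $5+d+\chi$. Adding both ends gives
$$e,e'\le2V+3d+6\ell+38.\tag{14}$$

Now suppose $\Sigma$ is flipped. One half carries at most $\ell+1$ admissible points, each of weight at most $1+2\delta$. The two adjacent vertices have total weight at most $2d+12$. So
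$$e\le2V+4d+\ell+12,\qquad e'\le\tfrac52(\ell+2).$$
By §4 and $R\le3/2$, a flipped segment has $d\le30$ and $u\ge d/28$. If $\ell<1$, then $e,e'\le6d+13\le235w$. If $\ell\ge1$, then (14) holds again.

It remains to bound the right side of (14) by $235(\frac12+u)$, using $R\le3/2$.

- In (H1), it is at most $k\ell^2+(3k+6)\ell+38$, with $0\le\ell\le3P/2$. By convexity it suffices to check the endpoints. The case $\ell=0$ is clear. At $\ell=3P/2$ the five columns give $335,\ 438,\ 428,\ 412,\ 469\frac7{16}$, all at most $470$.
- In (H2), use $V\le\ell d$. The required inequality is affine in each variable on $[0,9]\times[0,18]$. It holds at the four corners, with equality at $(9,18)$.
- In (H3), use (11). For fixed $\ell\le9$, the inequality is affine in $d\in[0,3\mu]$, and it is clear at $d=0$. At $d=3\mu$ it reads
$$42\ell+92+k(9+6\ell-\ell^2)\le470 .$$
This is affine in $k$, and it holds for $k=0$ and for $k=8$.

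So (a) holds, and Proposition 5.1 is proved. ∎

## 6. Proof of the Theorem

By (2), it suffices to show
$$\rho(S)+\sum e_t\le490,\qquad\sum e'_t\le480 .$$
By (9), at most two fibres satisfy (c).

*No fibre satisfies (c).* If all satisfy (a), both sums are at most $470$, and $\rho(S)\le20$. Otherwise $\rho(S)\le18$. Since $w\le2$, every fibre then has $e\le236w$ and $e'\le240w$. So the sums are at most $472$ and $480$.

*Exactly one fibre satisfies (c).* The others have total cost at most $43/42$, and in this range (b) implies (a). They contribute at most $235\cdot43/42<241$ to each sum. Since $e\in\mathbb Z$ and $e'\in\frac52\mathbb Z$, they contribute at most $240$. So both sums are at most $480$, and $\rho(S)\le10$.

*Two fibres satisfy (c).* Every other fibre has $w\le1/21$. As (H3) is excluded, $\ell\le12u$ and $d\le24u$. By (12), such a fibre has $n_t-1\le18w<1$. Its single admissible vertex has $\alpha=1$ and $\delta\le36w<2$, so it has weight $1$. Hence $e=e'=0$ for these fibres. Again both sums are at most $480$, and $\rho(S)\le10$.

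In every case $\rho(X)\le491$ and $\rho(\tilde B)\le194$. ∎
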